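\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\title[The zeroth law for the gCLMG equation]{The zeroth law of turbulence and
the enstrophy cascade for the generalised Constantin--Lax--Majda--De~Gregorio
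equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the viscous generalised Constantin--Lax--Majda--De~Gregorio equation
on the circle, with a smooth white in time force and any advection parameter
$a<-1$. We prove that all moments of the $L_{|a|}$-norm of the vorticity are
bounded uniformly in time and in the viscosity, while the rate of dissipation
stays away from zero. For $a=-2$ this establishes the dissipative anomaly and the
constant flux of enstrophy, found numerically by Matsumoto and Sakajo, and rules
out Kraichnan's spectrum. The proof rests on a maximum principle for a fractional
integral of the velocity gradient.
\end{abstract}

\maketitle

\section{The zeroth law}

The zeroth law of turbulence asserts that a fluid, stirred at large scales and
kept at a fixed amplitude, dissipates at a rate which does not vanish with the
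viscosity $\nu$. When the force is white in time, the mean dissipation of a
quadratic invariant is prescribed by the force. The content of the law is then
that the amplitude stays bounded as $\nu\to0$. For the 3d Navier--Stokes system
this is not known, and even a much weaker bound has to be assumed in order to
derive the 4/5-law \cite{BCPW}. For the 2d system on a torus it is false, since
the mean enstrophy is of order $\nu^{-1}$. For the Burgers equation it holds due
to Oleinik's one-sided estimate \cite{BK}, and the analogue of the 4/5-law is a
theorem \cite{GK}.

The Burgers equation has neither vortex stretching nor a nonlocal Biot--Savart
law. A 1d model which has both is the generalised
Constantin--Lax--Majda--De~Gregorio (gCLMG) equation \cite{CLM,DG,OSW}:
\begin{equation}\label{eq}
\om_t+a\,u\om_x-u_x\om=\nu\om_{xx}+\p_t\xi,\qquad u_x=H\om,\qquad
x\in S^1=\R/2\pi\Z .
\end{equation}
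Here $H$ is the Hilbert transform and $\p_t\xi$ is the force. If $a\le-1$, the
nonlinearity preserves $\int|\om|^{|a|}dx$, which for $a=-2$ is the enstrophy.
Matsumoto and Sakajo \cite{MS1} proposed \eqref{eq} with $a=-2$ as a model of
turbulence. Their simulations show a dissipative anomaly, a constant flux of
enstrophy, and an energy spectrum which deviates from Kraichnan's law
$k^{-3}(\log k)^{-1/3}$ \cite{Kr}. In \cite{MS2} they found evidence of a cascade
for several $a\in[-3,-1]$, while the case $a=-4$ remained undecided.

Rigorous results have so far concerned either smooth inviscid solutions or a fixed
viscosity. Inviscid solutions with $a<0$ can blow up \cite{CC}. Global
well-posedness of the viscous equation is studied in \cite{Ch} and, for random
data and forces, in \cite{TS}. Recently Fujita, Fukuizumi and Sakajo \cite{FFS}
proved for $a=-2$ that a stationary measure exists, and that it is unique and
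mixing if $\nu$ is large. For stationary solutions with $a=-2$ the balance of
enstrophy reads $\nu\EE\|\om_x\|^2=\eps$, where $\eps$ is the input rate, and it
gives only $\EE\|\om\|^2\le\eps/\nu$. To our knowledge it was open whether the
zeroth law, or even the relation $\nu\EE\|\om\|^2\to0$, holds for \eqref{eq}. In
this work we prove the zeroth law for every $a<-1$.

Section~\ref{s2} contains the setting. In Section~\ref{s3} we show that the
function
\[
v=-\Lambda^{-2/(1-a)}u_x,\qquad \Lambda=(-\p_x^2)^{1/2},
\]
solves a transport-diffusion equation whose nonlocal quadratic source has a sign.
This gives a one-sided bound for $v$ which does not depend on $\nu$. In
Section~\ref{s4} we use $v$ as a weight in the conserved integral and obtain the
main result, Theorem~\ref{t_main}. For stationary solutions it says that
\begin{equation}\label{intro1}
\sup_{0<\nu\le1}\ \EE\Big(\int|\om|^{|a|}dx\Big)^p<\infty
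\qquad\text{for all } p\ge1 .
\end{equation}

In Section~\ref{s5} we deduce that the rate of dissipation, and the flux
$\Pi_\nu(\ell)$ through any scale $\sqrt\nu\ll\ell\le1$, are bounded below
uniformly in $\nu$. For $a=-2$ we get the asymptotic
\[
\Pi_\nu(\ell)=\eps+O(\ell^2+\nu\ell^{-2}),
\]
its counterpart in the physical space, and bounds for the spectrum. These results
hold for all stationary solutions, so no uniqueness of the stationary measure is
needed. In Section~\ref{s6} we show that for $a=-2$ and without a force, every
non-zero smooth initial state dissipates enstrophy anomalously.

\medskip
\noindent{\it Notation.} Integrals in $x$ are taken over $S^1$ with respect to
the normalised Lebesgue measure. We write $|\cdot|_p$ for the $L_p$-norm,
$\|\cdot\|$ and $\lan\cdot,\cdot\ran$ for the norm and the scalar product in
$L_2$, and $\hat f_k$ for Fourier coefficients. By $H^n$ we denote the Sobolev
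space of functions with zero mean, with the norm $\|f\|_n=\|\Lambda^nf\|$. For a
random variable $Y$ we set $[Y]_p=(\EE|Y|^p)^{1/p}$. Always $0<\nu\le1$. Positive
constants $c,C,\dots$ may depend on $a$, on the force and on the exponents of
moments. Unless this is indicated, they do not depend on $\nu$ or on the initial
data.

\section{Stochastic gCLMG equation}\label{s2}

\subsection{The setting}
We fix $a<-1$ and denote
\[
r=-a>1,\qquad \beta=\frac2{1+r}\in(0,1),\qquad s=2-\beta=\frac{2r}{1+r}\in(1,2).
\]
The functions $\om$ and $u$ have zero mean, and $H$ has the symbol $-i\sgn k$, so
$u=-\Lambda^{-1}\om$. The force is given by
\[
\xi(t,x)=\sum_{k\ne0}\sigma_kw_k(t)e_k(x),\qquad
e_k=\sqrt2\cos kx,\quad e_{-k}=\sqrt2\sin kx\quad(k\ge1),
\]
where $w_k$ are independent standard Wiener processes. Except in
Section~\ref{s6}, we assume that
\[
\eps:=\tfrac12\sum\sigma_k^2>0,\qquad \sum|k|^n\sigma_k^2<\infty\quad\forall\,n .
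\]
In particular, it is enough to force one mode.

The nonlinearity of the equation is
\begin{equation}\label{N}
\cN(\om)=au\om_x-u_x\om=i\sum_{j,l}(rl+j)|l|\,\hat u_j\hat u_l\,e^{i(j+l)x}.
\end{equation}
The symmetric part of the symbol $(rl+j)|l|$ is at most
$\frac r2|j+l|(|j|+|l|)$ in modulus, as is seen by considering separately equal
and opposite signs of $j,l$. So $\cN$ has zero mean. If $j+l=k\ne0$ and
$jl\neq0$, then $|j|,|l|\le(2|kjl|)^{1/2}$. Hence
\begin{equation}\label{low}
|\hat\cN_k|\le C|k|^{3/2}\,\cE,\qquad\text{where}\quad
\cE=\cE(\om):=\|u\|_{1/2}^2\le C|\om|_r^2 .
\end{equation}

We will use the convex $C^2$-functions
\[
\eta_\kappa(y)=r^{-1}(\kappa^2+y^2)^{r/2},\qquad\text{where $\kappa=0$ if $r\ge2$,
and $0<\kappa\le1$ if $r<2$.}
\]
Integration by parts gives
\begin{equation}\label{cons}
\big|\lan\eta_\kappa'(\om),\cN(\om)\ran\big|
=\kappa^2\Big|\int u_x(\kappa^2+\om^2)^{r/2-1}dx\Big|\le C\kappa^r|\om|_r .
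\end{equation}

\subsection{Well-posedness}
Let a positive continuous semimartingale $Y$ with non-random $Y(0)$ satisfy
$dY\le\lambda Ydt+d\cM$, where $\cM$ is a local martingale and
$d\lan\cM\ran\le\lambda Y^2dt$. Then, by It\^o's formula and Fatou's lemma,
\begin{equation}\label{gron}
\EE\,Y(\tau)^p\le e^{p^2\lambda t}\,Y(0)^p\qquad
\text{for $p\ge1$ and stopping times $\tau\le t$.}
\end{equation}

Since $\cN=a(u\om)_x-(1+a)u_x\om$, it is a continuous quadratic map
$H^n\to H^{n-1}$ for each real $n\ge0$. So, by the usual fixed point argument and
parabolic smoothing, for each $\om_0\in H^0$ equation \eqref{eq} has a unique
local solution. It depends continuously on $\om_0$, is smooth in $x$ for $t>0$
(for $t\ge0$ if $\om_0$ is smooth), and extends as long as $\|\om\|$ is bounded.
Below we apply It\^o's formula to smooth solutions at each fixed $x$ and then
integrate in $x$.

Let $\om_0$ be smooth. By \eqref{cons} and the convexity of $\eta_\kappa$,
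estimate \eqref{gron} applies to $Y=1+\int\eta_\kappa(\om)dx$ with $\lambda=C$ (we
take $\kappa=1$ if $r<2$). So $|\om|_r$ does not blow up. Next,
\begin{equation}\label{L2}
d\|\om\|^2+2\nu\|\om_x\|^2dt
=\Big((2-r)\int u_x\om^2dx+2\eps\Big)dt+2\lan\om,d\xi\ran .
\end{equation}
By the Gagliardo--Nirenberg inequality the cubic term is bounded by
\begin{equation}\label{GN}
C|\om|_3^3\le C|\om|_1^{5/3}\|\om_x\|^{4/3}\le\nu\|\om_x\|^2+C_\nu|\om|_r^5 .
\end{equation}
Therefore $\|\om\|$ does not blow up either. Thus solutions are global, they
define a Feller Markov process in $H^0$, and
\begin{equation}\label{short}
\EE|\om(t)|_r^p\le Ce^{Ct}(1+|\om_0|_r)^p .
\end{equation}

\section{A one-sided estimate}\label{s3}

\subsection{A pointwise inequality}
Let $J$ be the Fourier multiplier with the symbol $i\sgn(k)|k|^{-\beta}$, equal to
zero at $k=0$. We set
\[
v=J\om=-\Lambda^{-\beta}u_x,\qquad \zeta=J\xi .
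\]
Then $v_x=\Lambda^su$. As $\beta r>1$, the Sobolev embedding gives
\begin{equation}\label{sob}
|v|_\infty\le C|\om|_r .
\end{equation}
Applying $J$ to \eqref{eq} we get
\begin{equation}\label{veq}
v_t+auv_x+Q=\nu v_{xx}+\p_t\zeta,\qquad Q:=J\cN(\om)+r\,u\Lambda^su .
\end{equation}

\begin{proposition}\label{p_Q}
There is $c_0=c_0(a)>0$ such that for every smooth $\om$ with zero mean and every
$x\in S^1$,
\begin{equation}\label{Q}
Q(x)\ge c_0\big(u(x)^2+v(x)^2+\cE(\om)\big).
\end{equation}
\end{proposition}

Pointwise inequalities for the equation on $u_x$ itself were used to prove blow-up
in \cite{CC,BKP}; see also \cite{SV} for $a=-1$. The use of the Mellin transform to
find the sign of such a quadratic form goes back to C\'ordoba, C\'ordoba and
Fontelos \cite{CCF}. Here we apply it in the frequency variable, and no symmetry
of $\om$ is assumed.

\begin{proof}
{\it Step 1: two quadratic forms.} By \eqref{N},
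\[
Q(x)=\sum_{j,l}\Big(r|l|^s-\sgn(j+l)|j+l|^{-\beta}(rl+j)|l|\Big)
\hat u_j\hat u_l\,e^{i(j+l)x},
\]
where the second term in the brackets is absent if $j+l=0$. Fix $x$, and for
$j\ge1$ write $z_j=\hat u_je^{ijx}=z_j'+iz_j''$ with real $z'_j,z''_j$.
Collecting the terms with opposite and with equal signs of the frequencies, we get
\begin{equation}\label{AB}
Q(x)=\sum_{j,l\ge1}\big(A\,z_j\bar z_l+B\re(z_jz_l)\big)
=\sum_{j,l\ge1}\big((A+B)z_j'z_l'+(A-B)z_j''z_l''\big),
\end{equation}
where
\begin{align*}
A=A(j,l)&=r\big(j^s+l^s-|j-l|^{s-1}(j+l)\big),\\
B=B(j,l)&=r\big(j^s+l^s-(j+l)^s\big)+2(r-1)\,jl\,(j+l)^{s-2}.
\end{align*}

{\it Step 2: their Mellin transforms.} Each kernel $K\in\{A,B\}$ is continuous on
$(0,\infty)^2$, symmetric and homogeneous of degree $s$, and $K(t,1)=O(t)$ as
$t\to0$. For $\lambda\in\R$ put $\mu=s/2+i\lambda$, so that $\bar\mu=s-\mu$, and
define
\[
\tilde K(\lambda)=\int_0^\infty K(t,1)\,t^{-\mu-1}dt
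=2\re\int_0^1K(t,1)\,t^{-\mu-1}dt .
\]
This is the Fourier transform of the even, exponentially decaying function
$\tau\mapsto e^{-s\tau/2}K(e^\tau,1)$. We use Euler's beta integrals and their
analytic continuations, valid for $s-1<\re\mu<1$:
\begin{gather*}
\int_0^1\big(1-(1-t)^{s-1}\big)\frac{dt}{t^{\mu+1}}
=-\frac1\mu-\frac{\Gamma(-\mu)\Gamma(s)}{\Gamma(s-\mu)},\qquad
\int_0^1(1-t)^{s-1}\frac{dt}{t^{\mu}}
=\frac{\Gamma(1-\mu)\Gamma(s)}{\Gamma(1+s-\mu)},\\
\int_0^\infty\big((1+t)^s-1-t^s\big)\frac{dt}{t^{\mu+1}}
=\frac{\Gamma(-\mu)\Gamma(\mu-s)}{\Gamma(-s)},\\
\int_0^\infty(1+t)^{s-2}\frac{dt}{t^{\mu}}
=\frac{\Gamma(1-\mu)\Gamma(1+\mu-s)}{\Gamma(2-s)}.
\end{gather*}
Since $\int_0^1t^{s-\mu-1}dt=1/\bar\mu$ and $\re(1/\bar\mu-1/\mu)=0$, the first
two of them give
\[
\tilde A=-2r\,\Gamma(s)\re\frac{(\bar\mu-\mu)\Gamma(-\mu)}{\Gamma(1+\bar\mu)}
=-\frac{4r}\pi\,\Gamma(s)\,|\Gamma(-\mu)|^2\re\big(i\lambda\sin\pi\bar\mu\big),
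\]
where we used the reflection formula. The last two give
\[
\tilde B=\frac{|\Gamma(-\mu)|^2}{\Gamma(-s)}
\Big(-r+\frac{2(r-1)}{s(s-1)}|\mu|^2\Big)
=\frac{|\Gamma(-\mu)|^2}{\Gamma(-s)}\,\frac{4r}{s^2}\,\lambda^2 .
\]
The last equality is where the value of $\beta$ matters: it implies that
$2(r-1)/(s(s-1))=4r/s^2$. As $1/\Gamma(-s)=-s\Gamma(s)\sin(\pi s)/\pi$ and
$\cos(\pi s/2)<0$, we arrive at
\begin{equation}\label{symb}
\tilde A\pm\tilde B=\frac{4r}\pi\,\Gamma(s)\,\Big|\cos\frac{\pi s}2\Big|\,
|\Gamma(-\mu)|^2\Big(\lambda\sinh\pi\lambda\pm\frac2s\,\lambda^2\sin\frac{\pi s}2\Big).
\end{equation}
Here $\lambda\sinh\pi\lambda\ge\pi\lambda^2$ and $2/s<\pi$. By Stirling's formula,
$|\Gamma(-\mu)|^2\sim2\pi|\lambda|^{-s-1}e^{-\pi|\lambda|}$ as
$|\lambda|\to\infty$. Hence both functions \eqref{symb} lie between positive
multiples of the integrable function
\[
\rho(\lambda)=\min(\lambda^2,|\lambda|^{-s}).
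\]
By Fourier inversion,
$K(j,l)=\frac1{2\pi}\int\tilde K(\lambda)j^\mu l^{\bar\mu}d\lambda$. Inserting this
in \eqref{AB} we find that
\begin{equation}\label{QD}
Q(x)\ge c\int_\R\rho(\lambda)|D(\lambda)|^2d\lambda,\qquad
D(\lambda)=\sum_{j\ge1}z_j\,j^{s/2+i\lambda}.
\end{equation}

{\it Step 3: the terms $u^2$ and $v^2$.} For $\gamma>0$ take a Schwartz function
$\phi$ on $\R$ with zero integral, equal to $e^{-\gamma\tau}$ for $\tau\ge0$. Then
$\int|\hat\phi|^2\rho^{-1}d\lambda<\infty$, so by \eqref{QD}
\[
\Big|\sum_{j\ge1}z_jj^{s/2-\gamma}\Big|^2
=\Big|\frac1{2\pi}\int\hat\phi\,D\,d\lambda\Big|^2\le C_\gamma Q(x).
\]
We have $u(x)=2\re\sum z_j$ and $v(x)=2\re\big(-i\sum j^{s-1}z_j\big)$. Taking
$\gamma=s/2$ and $\gamma=1-s/2$ we get $u(x)^2+v(x)^2\le CQ(x)$.

{\it Step 4: the term $\cE$.} Let $0\ne\chi\in C_0^\infty(-1,1)$ have zero
integral, and set
\[
f_h(\tau)=\sum_{j\ge1}z_jj^{s/2}\chi\Big(\frac{\tau-\log j}h\Big).
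\]
Since $\int_0^1|\hat\chi(h\lambda)|^2h^{s-1}dh\le C\rho(\lambda)$, Plancherel's
theorem and \eqref{QD} give
\[
\int_0^1\!\!\int_\R|f_h(\tau)|^2\,h^{s-3}\,d\tau\,dh\le CQ(x).
\]
For $l\ne j$ we have $|\log l-\log j|\ge1/(2j)$. So the regions
$\{|\tau-\log j|<h<1/(4j)\}$ are disjoint, and in the $j$-th of them only the
$j$-th term of $f_h$ is present. The left-hand side is therefore at least
\[
c\sum_{j\ge1}|z_j|^2j^s\int_0^{1/(4j)}h^{s-2}dh=c'\sum_{j\ge1}j|z_j|^2
=\tfrac12c'\,\cE .\qedhere
\]
\end{proof}

\subsection{The maximum principle}
In the rest of this section $\om(t)$ is a solution with a smooth non-random
$\om_0$. We denote
\[
m(t)=\max_xv(t,x)\ge0,\qquad
R_n=1+\sup_{n\le t\le n+1}|\zeta(t)-\zeta(n)|_{C^2},\qquad n=0,1,\dots
\]
The variables $R_n$ are identically distributed and have all moments. The next
lemma plays the role of Oleinik's estimate.

\begin{lemma}\label{l_ol}
For $n<t\le n+1$,
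\[
m(t)\le CR_n+\min\Big(m(n),\frac2{c_0(t-n)}\Big),\qquad
c_0\int_n^{n+1}\cE\,dt\le m(n)+CR_n^2 .
\]
\end{lemma}

\begin{proof}
Let $\tilde\zeta=\zeta-\zeta(n)$ and $\tilde v=v-\tilde\zeta$. Then $\tilde v$ is
$C^1$ in $t$, and by \eqref{veq} and \eqref{Q}
\[
\tilde v_t+au\tilde v_x-\nu\tilde v_{xx}
=-Q-au\tilde\zeta_x+\nu\tilde\zeta_{xx}
\le-\tfrac12c_0\tilde v^2-c_0\cE+CR_n^2 .
\]
Here the term $c_0u^2$ in \eqref{Q} has absorbed $au\tilde\zeta_x$. The function
$\tilde m=\max_x\tilde v$ is Lipschitz, and it is non-negative since $\tilde v$
has zero mean. For a.e.\ $t$ it satisfies
\[
\tilde m'\le-\tfrac12c_0\tilde m^2-c_0\cE+CR_n^2 .
\]
Comparison with the supersolutions $C'R_n+m(n)$ and $C'R_n+2/(c_0(t-n))$ gives
the first assertion. Integration in $t$ gives the second.
\end{proof}

In particular, for any integer $T\ge1$,
\begin{equation}\label{mT}
m(T)\le CR_{T-1},\qquad
\sup_{0\le t\le T}m(t)\le m(0)+CR^*_T,\qquad R_T^*:=\max_{0\le n<T}R_n .
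\end{equation}

\subsection{The large scales are not small}
Fix $k_0$ with $\sigma_{k_0}\ne0$ and set $X(t)=\lan\om(t),e_{k_0}\ran$. Note that
$X^2\le C\cE$.

\begin{lemma}\label{l_nd}
There are $\delta_0,c_1>0$, independent of $\nu$ and $\om_0$, such that
\[
\int_1^2\PP\big(|X(t)|>\delta_0\big)\,dt\ge\tfrac12,\qquad
\EE\int_0^2\min(\cE,1)\,dt\ge c_1 .
\]
\end{lemma}

\begin{proof}
We have $dX=b\,dt+\sigma_{k_0}dw_{k_0}$, where $|b|\le C(1+\cE)$ by \eqref{low}.
Lemma~\ref{l_ol} with $n=1$ and \eqref{mT} imply that $\EE\int_1^2|b|\,dt\le C$.
Hence also $\EE|X(2)-X(1)|\le C$. Take $g\in C^2(\R)$ with $g'(0)=0$ and
$\mathbf 1_{[-\delta,\delta]}\le g''\le\mathbf 1_{[-2\delta,2\delta]}$, so that
$|g'|\le2\delta$. By It\^o's formula,
\[
\tfrac12\sigma_{k_0}^2\int_1^2\PP(|X|\le\delta)\,dt
\le\EE\big(g(X(2))-g(X(1))\big)-\EE\int_1^2g'(X)\,b\,dt\le C\delta .
\]
A small $\delta=\delta_0$ gives the first inequality, and the second follows from
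it.
\end{proof}

\section{Estimates, uniform in the viscosity}\label{s4}

\begin{theorem}\label{t_main}
Let $a<-1$ and $r=|a|$. For every $p\ge1$ there are $C_p,\gamma_p>0$ such that for
all $\nu\in(0,1]$, all smooth $\om_0$ with zero mean and all $t\ge0$,
\[
\EE|\om(t)|_r^p\le C_p\big(1+e^{-\gamma_pt}|\om_0|_r^{2rp}\big).
\]
\end{theorem}

Let us explain the idea for $a=-2$. The nonlinearity transports $\om^2$ as a
density. If $M>\max v$, then by \eqref{veq} the function $M-v$ is a positive
supersolution for the same transport. So the nonlinearity decreases
$\int\om^2/(M-v)\,dx$. The viscosity decreases it as well, because $y^2/z$ is a
convex function of $(y,z)$, as in relative entropy inequalities \cite{MMP}. The
rate of decay is $Q/(M-v)$, and by Lemma~\ref{l_nd} the force keeps it from being
small.

\begin{proof}
Define
\[
V(\om)=\int|\om|^r(1+|v|)^{1-r}dx,\qquad U(\om)=(1+\max v)^r\,(1+V(\om)),
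\]
and write $V(t),U(t)$ for their values on the solution. By \eqref{sob} we have
$|\om|_r^r\le(1+C|\om|_r)^{r-1}V$. Hence
\begin{equation}\label{equiv}
c\,|\om|_r\le U(\om)\le C(1+|\om|_r)^{2r}.
\end{equation}
We will show that $U^p$ is a Lyapunov function for a time step $T$ which does not
depend on $\nu$. Let $T\ge2$ be an even integer. Until $T$ is fixed, only the
constants $C_T$ and $K$ depend on it.

{\it Step 1: the weighted integral.} For $0\le t\le T$ set
\[
M(t)=\max\Big(\sqrt T,\ 2\sup_{t'\le t}m(t')\Big),\qquad W(t,x)=M(t)-v(t,x).
\]
The process $M$ is adapted, continuous and non-decreasing, and
\begin{equation}\label{W}
W\ge\tfrac12M\ge\tfrac12\sqrt T,\qquad \tfrac13(1+|v|)\le W\le M(1+|v|).
\end{equation}
Let $\kappa=0$ if $r\ge2$ and $\kappa=T^{-1/r}$ if $r<2$, and put
\[
h(y,z)=(\kappa^2+y^2)^{r/2}z^{1-r},\qquad F(t)=\int h(\om,W)\,dx .
\]
The function $h$ is $C^2$ on $\R\times(0,\infty)$. It is convex there, since
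$h=z\,|(\kappa,y)/z|^r$ and the function $|\cdot|^r$ is convex on $\R^2$. By
\eqref{W},
\begin{equation}\label{FV}
V\le M^{r-1}F,\qquad F\le C(1+V).
\end{equation}

The pair $(\om,W)$ satisfies
\begin{align*}
d\om&=(-au\om_x+u_x\om+\nu\om_{xx})\,dt+d\xi,\\
dW&=(-auW_x+Q+\nu W_{xx})\,dt+dM-d\zeta .
\end{align*}
We apply It\^o's formula to $F$ and estimate the resulting terms.

(i) Since $h_z\le0$, the term with $dM$ is non-positive. So is the viscous term,
which equals $-\nu\int d^2h\big((\om_x,W_x),(\om_x,W_x)\big)dx$.

(ii) Transport and stretching contribute
\[
\int u_x(ah+\om h_y)\,dx
=-r\kappa^2\int u_x(\kappa^2+\om^2)^{r/2-1}W^{1-r}dx .
\]
This vanishes if $r\ge2$. If $r<2$, it is at most $CT^{-1}M^{1-r}|\om|_r$. By
\eqref{sob}, $|\om|_r^r\le(M+C|\om|_r)^{r-1}F$. Considering the cases
$|\om|_r\ge M$ and $|\om|_r<M$ we see that $M^{1-r}|\om|_r\le C(1+F)$. So the
contribution is at most $C(1+F)/T$.

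(iii) The source $Q$ contributes $-(r-1)\int hQW^{-1}dx$. By \eqref{Q},
\[
\frac QW\ge c_0\frac{v^2+\cE}{M+|v|}\ge\frac{c_0\min(\cE,1)}{2M},
\]
where for the last inequality we use the term $\cE$ if $|v|\le M$, and the term
$v^2$ otherwise. So the contribution is at most $-\alpha F$, where
\[
\alpha(t)=c_2\,\frac{\min(\cE(t),1)}{M(t)},\qquad
c_2=\min\big(1,\tfrac12(r-1)c_0\big).
\]

(iv) By \eqref{W} and Young's inequality, at the point $(\om,W)$ we have
\[
h_{yy}+h_{zz}\le CT^{-1}h+C_T,\qquad |h_y|+|h_z|\le CT^{-1/2}h+C_T .
\]
(If $r<2$, then simply $h_{yy}\le C\kappa^{r-2}$.) By convexity,
$|h_{yz}|\le h_{yy}+h_{zz}$. As $\sum\sigma_k^2(|e_k|_\infty^2+|Je_k|_\infty^2)$
is finite, these inequalities bound the It\^o correction and the quadratic
variation.

Altogether, with a local martingale $\cM$,
\begin{equation}\label{dF}
dF\le\big(-\alpha F+CT^{-1}F+C_T\big)dt+d\cM,\qquad
d\lan\cM\ran\le\big(CT^{-1}F^2+C_T\big)dt .
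\end{equation}
Let $G(t)=\int_0^t\alpha\,dt'$, so that $0\le G\le\sqrt T$. Set $Y=K+e^{G}F$, where
$K=K(T)\ge1$ is so large that $C_Te^{2\sqrt T}\le K/T$. By \eqref{dF}, estimate
\eqref{gron} applies to $Y$ with $\lambda=C/T$. Using \eqref{FV} we get
\[
[Y(T)]_{2p}\le C\,(V(0)+K).
\]
Again by \eqref{FV}, $U(T)\le(1+m(T))^r+\Theta\,Y(T)$, where
\[
\Theta=(1+m(T))^rM(T)^{r-1}e^{-G(T)}.
\]
The moments of $m(T)$ are bounded by \eqref{mT}. So H\"older's inequality gives
\begin{equation}\label{UT}
[U(T)]_p\le C+C\,[\Theta]_{2p}\,(V(0)+K).
\end{equation}

{\it Step 2: the factor $\Theta$.} For every $q\geq1$ we have
$\EE(R_T^*)^q\le C_qT$. Therefore
\[
[R_T^*]_q\le C_q\sqrt T,\qquad
\PP\big(R^*_T>c\sqrt T\big)\le C_{c,n}T^{-n}\quad\forall\,c,n>0 .
\]
From this and \eqref{mT},
\begin{equation}\label{Th1}
[\Theta]_{2p}\le C\big(\sqrt T+m(0)\big)^{r-1}\,[e^{-G(T)}]_{4p}.
\end{equation}
We claim that for all large $T$,
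\begin{equation}\label{Th2}
[\Theta]_{2p}\le CT^{-1/2}(1+m(0))^r .
\end{equation}
If $m(0)\ge\sqrt T/4$, this follows from \eqref{Th1} since $G\ge0$. Let
$m(0)<\sqrt T/4$. Then by \eqref{mT} we have $M\equiv\sqrt T$ outside an event of
probability $O(T^{-n})$, for any $n$. So
\[
\EE e^{-4pG(T)}\le C_nT^{-n}+\EE\exp\Big(-\theta\int_0^T\min(\cE,1)\,dt\Big),
\qquad\theta=4pc_2T^{-1/2}.
\]
Take $T$ so large that $\theta\le1/2$. As $e^{-y}\le1-y/2$ for $0\le y\le1$,
Lemma~\ref{l_nd} gives
\[
\EE\exp\Big(-\theta\int_0^2\min(\cE,1)\,dt\Big)\le1-\tfrac12c_1\theta
\]
for all smooth initial data. By the Markov property, the expectation over $[0,T]$
is at most $(1-\frac12c_1\theta)^{T/2}\le e^{-c\sqrt T}$. Thus $[e^{-G(T)}]_{4p}$
decays faster than any power of $T$, and \eqref{Th1} again implies \eqref{Th2}.

{\it Step 3: iteration.} In \eqref{UT} we use \eqref{Th2} for the term with $V(0)$
and \eqref{Th1} for the term with $K$. This gives
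\[
[U(T)]_p\le C+CT^{-1/2}U(0)+CK\big(\sqrt T+m(0)\big)^{r-1}.
\]
Now fix $T$ such that $CT^{-1/2}\le1/4$. By Young's inequality the last term is at
most $\frac14(1+m(0))^r+C_T\le\frac14U(0)+C_T$. Hence
$[U(T)]_p\le\frac12U(0)+C'$, and so
\[
\EE\,U(T)^p\le\tfrac34\,U(0)^p+C'' .
\]
The constants $T$ and $C''$ do not depend on $\nu$ and $\om_0$. By the Markov
property, $\EE\,U(nT)^p\le(3/4)^nU(0)^p+4C''$ for all $n$. In view of
\eqref{equiv} this proves the theorem for $t=nT$. For other $t$ it follows from
\eqref{short}.
\end{proof}

\section{The zeroth law and the cascade}\label{s5}

\subsection{Any $a<-1$}
By \eqref{L2}, \eqref{GN} and Theorem~\ref{t_main}, the time averages of
$\EE\|\om_x\|^2$ are bounded for each fixed $\nu$. So the Krylov--Bogolyubov
argument provides a stationary measure in $H^0$. Any such measure is concentrated
on smooth functions. In this section $\om=\om^\nu$ is an arbitrary stationary
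solution.

Following \cite{MS2}, we introduce the filtered fields
$f_\ell=e^{\ell^2\p_x^2/2}f$. We define the rate of dissipation of
$r^{-1}\int|\om|^rdx$, and its flux through a scale $\ell>0$, as
\[
\eps_\nu=(r-1)\,\nu\,\EE\int|\om|^{r-2}\om_x^2\,dx,\qquad
\Pi_\nu(\ell)=\EE\big\lan|\om_\ell|^{r-2}\om_\ell,\ \cN(\om)_\ell\big\ran
\]
(in the first integral the integrand is zero where $\om=0$).

\begin{theorem}\label{t_zero}
Let $a<-1$. Then for all $\nu\in(0,1]$ and all stationary solutions:

1) $\EE|\om|_r^p\le C_p$ for each $p\ge1$, and $c\le\EE\|u\|^2\le C$;

2) $\eps_\nu\ge c$, and $\Pi_\nu(\ell)\ge c$ for $C\sqrt\nu\le\ell\le1$;

3) if $a\le-2$, then also $\eps_\nu\le C$, and $\Pi_\nu(\ell)\le C$ for the same
$\ell$.
\end{theorem}

\begin{proof}
For any $L>0$, stationarity and Theorem~\ref{t_main} give
\[
\EE\min(|\om|_r^p,L)\le
\EE\min\big(C_p(1+e^{-\gamma_pt}|\om(0)|_r^{2rp}),L\big).
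\]
Letting $t\to\infty$ and then $L\to\infty$ we obtain the upper bounds in 1), that
is, \eqref{intro1}. By Lemma~\ref{l_nd}, $\PP(|X|>\delta_0)\ge1/2$. This gives the
lower bound in 1).

Now let $0\le\ell\le1$, where $f_0=f$. It\^o's formula for
$\int\eta_\kappa(\om_\ell)dx$ and stationarity imply that
\begin{equation}\label{bal}
\EE\lan\eta_\kappa'(\om_\ell),\cN(\om)_\ell\ran
+\nu\,\EE\int\eta''_\kappa(\om_\ell)(\p_x\om_\ell)^2dx=I,
\end{equation}
where
\[
I=\tfrac12\sum_k\sigma_k^2e^{-\ell^2k^2}\,\EE\int\eta_\kappa''(\om_\ell)e_k^2\,dx .
\]
Indeed, by 1), \eqref{low} and \eqref{cons}, all terms in It\^o's formula except
the viscous one are integrable, and the stochastic integral is a martingale. So
the viscous term is integrable too.

If $r\ge2$, then $I\le C$ by 1). Let us show that always $I\ge c$, uniformly in
$\nu,\ell$ and $\kappa$. We have
$\EE\int|\om_\ell e_{k_0}|dx\ge e^{-k_0^2/2}\EE|X|\ge c$. In the product of the
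probability space and $S^1$ consider the set
\[
\Sigma=\{\delta\le|\om_\ell|\le\delta^{-1},\ |e_{k_0}|\ge\delta\}.
\]
By 1), its complement contributes at most $C(\delta+\delta^{r-1})$ to
$\EE\int|\om_\ell e_{k_0}|dx$. So for a small fixed $\delta$ the measure of
$\Sigma$ is bounded below. On $\Sigma$ we have
$\eta_\kappa''(\om_\ell)e_{k_0}^2\ge c$. Hence $I\ge c$.

Take $\ell=0$. By \eqref{cons} the first term in \eqref{bal} is $O(\kappa^r)$. The
second equals $\eps_\nu$ if $r\ge2$. If $r<2$, it is at most $\eps_\nu/(r-1)$,
since $\eta_\kappa''(y)\le|y|^{r-2}$, and we let $\kappa\to0$. This proves the
assertions on $\eps_\nu$.

If $\ell>0$, the second term in \eqref{bal} equals
$-\nu\EE\lan\eta'_\kappa(\om_\ell),\p_x^2\om_\ell\ran$. It is $O(\nu\ell^{-2})$ by
1), because $|\p_x^2\om_\ell|_r\le C\ell^{-2}|\om|_r$. The first term equals
$\Pi_\nu(\ell)$ if $r\ge2$. If $r<2$, it converges to $\Pi_\nu(\ell)$ as
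$\kappa\to0$, by \eqref{low} and dominated convergence. This proves the assertions
on $\Pi_\nu$.
\end{proof}

\subsection{Exact laws for $a=-2$}
Now $r=2$, and \eqref{bal} with $\ell=0$ gives $\nu\EE\|\om_x\|^2=\eps$. Denote
$f^l(x)=f(x+l)$ and consider the third order moment
\[
S(l)=-\EE\int(u^l-u)\,\om\,\om^l\,dx
+\frac12\int_0^l\EE\int(u_x+u_x^y)\,\om\,\om^y\,dx\,dy .
\]
Its derivative $S'$ is the K\'arm\'an--Howarth--Monin flux of enstrophy, which was
introduced and measured numerically in \cite{MS2}.

\begin{theorem}\label{t_flux}
Let $a=-2$. Then for all stationary solutions and $0<\ell,l\le1$,
\[
|\Pi_\nu(\ell)-\eps|\le C(\ell^2+\nu\ell^{-2}),\qquad
|S(l)-\eps l|\le C(l^3+\sqrt\nu).
\]
In particular, $\Pi_\nu(l)=\eps+o(1)$ and $S(l)=\eps l+o(l)$ if $l\to0$ and
$l/\sqrt\nu\to\infty$.
\end{theorem}

\begin{proof}
For $r=2$ the right-hand side of \eqref{bal} is
$\frac12\sum\sigma_k^2e^{-\ell^2k^2}=\eps+O(\ell^2)$. This gives the first
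inequality.

For the second we follow the derivation of the 4/5-law for the Burgers equation in
\cite{GK} (cf.\ \cite{BCPW}), applying It\^o's formula to the correlation
$\lan\om,\om^l\ran$. As $\cN=-2u\om_x-u_x\om$, we have
\begin{align*}
\lan\cN,\om^l\ran+\lan\cN^l,\om\ran
&=\int\big((u_x-u_x^l)\om\om^l-2(u^l-u)\om\om_x^l\big)dx\\
&=-2\,\p_l\int(u^l-u)\om\om^ldx+\int(u_x+u_x^l)\om\om^ldx .
\end{align*}
These terms are bounded by $C\|\om\|^2\|\om_x\|$, so they are integrable. By
stationarity,
\[
S'(l)=\tfrac12\sum\sigma_k^2\cos kl-\nu\,\EE\lan\om_x,\om_x^l\ran .
\]
Integrating in $l$ we get $S(l)=\eps l+O(l^3)-\nu\EE\lan\om_x,\om^l\ran$. By
Theorem~\ref{t_zero}, the last term is at most
$(\nu\EE\|\om_x\|^2)^{1/2}(\nu\EE\|\om\|^2)^{1/2}\le C\sqrt\nu$ in modulus.
\end{proof}

Finally, let $E_\nu(k)=\EE|\hat u_k|^2$ be the energy spectrum.

\begin{corollary}\label{c_sp}
Let $a=-2$ and $\delta>0$. Then
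\[
c_\delta N^{-1/2-\delta}\le\sum_{k>N}k^2E_\nu(k)\le C
\qquad\text{for}\quad C_\delta\le N\le c\,\nu^{-1/2},
\]
and the upper bound holds for all $N\ge0$.
\end{corollary}

So $E_\nu(k)$ cannot be bounded below by $ck^{-3}(\log k)^{-1}$ on a range
$k_1\le k\le k_\nu$ with $k_\nu\to\infty$. This excludes the law $k^{-3}$, with or
without Kraichnan's correction. On the other hand, a bound $E_\nu(k)\le Ck^{-q}$,
uniform in $k$ and $\nu$, is possible only if $q\le7/2$.

\begin{proof}
The upper bound is item 1) of Theorem~\ref{t_zero}. Let $\chi:\R\to[0,1]$ be an
even Lipschitz function, equal to $1$ on $[-2,2]$ and to $0$ outside $(-3,3)$. Let
$P$ be the Fourier multiplier with the symbol $\chi_k=\chi(k/N)$. It\^o's formula
for $\lan\om,P\om\ran$ gives
\[
\EE\lan\cN,P\om\ran\ge\tfrac12\sum\chi_k\sigma_k^2-9\nu N^2\,\EE\|\om\|^2
\ge\eps/2\qquad\text{if }\ C\le N\le c\nu^{-1/2}.
\]
Since $\hat\cN_k=-i\sum_l(k+l)\hat u_{k-l}\hat\om_l$, symmetrisation in $k,l$
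shows that
\[
|\lan\cN,P\om\ran|\le\frac12\sum_{k\ne l}
\frac{|k+l|\,|\chi_k-\chi_l|}{|k-l|}\,|\hat\om_{k-l}\hat\om_k\hat\om_l| .
\]
The fraction vanishes unless $\min(|k|,|l|)<3N$ and $\max(|k|,|l|)>2N$. It is
bounded: for $|k+l|\le12N$ since $\chi$ is Lipschitz, and otherwise since
$|k-l|\ge|k+l|/2$. In each non-zero term the smallest of $|k|,|l|,|k-l|$ is less
than $3N$, and the other two exceed $N$. Denoting
$\Omega_N=\sum_{|k|>N}|\hat\om_k|^2$, we get
\[
|\lan\cN,P\om\ran|\le C\,\Omega_N\sum_{|j|<3N}|\hat\om_j|
\le CN^{1/2}\|\om\|\,\Omega_N .
\]
By Theorem~\ref{t_zero}, the event $\{\|\om\|>N^\delta\}$ contributes at most
$C_\delta/N$ to $\EE\|\om\|\Omega_N$. So
$\eps/2\le CN^{1/2+\delta}\EE\Omega_N+C_\delta N^{-1/2}$, and the lower bound
follows.
\end{proof}

\section{Anomalous dissipation for the free equation}\label{s6}

Proposition~\ref{p_Q} also yields a dissipative anomaly without any force.

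\begin{theorem}\label{t_free}
Let $a=-2$ and $\xi=0$. Let $\om_0\not\equiv0$ be smooth with zero mean, and let
$v_0=J\om_0$. Then the solutions $\om^\nu$ with $\om^\nu(0)=\om_0$ satisfy
\[
\lim_{T\to\infty}\,\liminf_{\nu\to0}\ 2\nu\int_0^T\|\om^\nu_x\|^2dt
\ \ge\ \int_{\{v_0<0\}}\om_0^2\,dx\ >\ 0 .
\]
\end{theorem}

\begin{proof}
In this proof constants may depend on $\om_0$. We have
\begin{equation}\label{en}
\|\om(T)\|^2+2\nu\int_0^T\|\om_x\|^2dt=\|\om_0\|^2 .
\end{equation}
By \eqref{veq} and \eqref{Q}, $m'\le-c_0m^2$. So $|v(t)|_1\le2m(t)\le2/(c_0t)$.
Since also $\|v\|_{2/3}=\|\om\|\le\|\om_0\|$, interpolation shows that
$|v(t)|_\infty\to0$ as $t\to\infty$, uniformly in $\nu$.

Given $\delta>0$, fix $T$ such that $|v(T)|_\infty\le\delta$ for all $\nu$. Let
$\Phi$ be a smooth non-decreasing function, equal to $0$ on $(-\infty,-2\delta]$
and to $1$ on $[-\delta,\infty)$. Then
\[
\frac d{dt}\int\Phi(v)\om^2dx=-\int\Phi'(v)Q\om^2dx
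-\nu\int\big(\Phi''v_x^2\om^2+4\Phi'v_x\om\om_x+2\Phi\,\om_x^2\big)dx .
\]
The terms with $Q$ and with $\om_x^2$ are non-positive. For the other two we note
that
\[
\|v_x\om\|\le\|\om\|_{1/3}\,|\om|_\infty
\le C\|\om\|^{7/6}\|\om_x\|^{5/6}\le C\|\om_x\|^{5/6}.
\]
So the right-hand side is at most $C_\delta\,\nu(1+\|\om_x\|^{11/6})$. By
\eqref{en} and H\"older's inequality, its integral over $[0,T]$ is at most
$C_{\delta,T}\,\nu^{1/12}$. As $\Phi(v(T))\equiv1$, we get
\[
\limsup_{\nu\to0}\|\om^\nu(T)\|^2\le\int\Phi(v_0)\om_0^2\,dx
\le\int_{\{v_0>-2\delta\}}\om_0^2\,dx .
\]
Using \eqref{en} and letting $\delta\to0$ we obtain the first inequality of the
theorem.

Finally, let $v_0$ attain its minimum at $x_0$. Then $v_0(x_0)<0$, and
$\p_x\om_0(x_0)=\Lambda^{5/3}v_0(x_0)<0$ by the integral representation of the
fractional Laplacian. So $\om_0$ does not vanish identically near $x_0$, and the
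integral over $\{v_0<0\}$ is positive.
\end{proof}

\begin{remark}
1) On the line, $\om=\sgn(x)|x|^{-1/(1-a)}$ solves the steady inviscid equation
away from the origin. For $a=-2$ this suggests the spectrum $k^{-10/3}$, which
agrees with Corollary~\ref{c_sp}. We do not prove this exponent.

2) For $a\ne-2$ Theorem~\ref{t_zero} bounds the flux, but does not show that it is
asymptotically independent of $\ell$.

3) The method does not cover $a=-1$, since there $Q\equiv0$.
\end{remark}

\end{document}
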